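# Node-connectivity network design with a ratio independent of the number of nodes

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Survivable Network problem we are given an $n$-node graph with edge costs and requirements $r_{st}\le k$, and we seek a cheapest subgraph that has $r_{st}$ internally node-disjoint $st$-paths for every pair $s,t$. Ratio $2$ is known for $k\le 2$. For every $k\ge 3$ the best known ratio has been the $O(k^3\log n)$ of Chuzhoy and Khanna.

We give a deterministic polynomial time algorithm with ratio $O(k^{18})$, measured against the standard linear relaxation. Thus the problem has a constant ratio for every fixed $k$. Since it is hard to approximate within $k^{\varepsilon}$, its approximability is $k^{\Theta(1)}$. The algorithm is a primal-dual method in which the payment of a set towards an edge is credited only to cuts that do not cross this set.

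**Keywords:** node-connectivity, survivable network, primal-dual method, approximation algorithm

## 1. Introduction

A recurring question in network design is how much of what is known for edge-connectivity remains true for node-connectivity. Nutov [16] carried several edge-connectivity techniques over to node-connectivity $2$. We study this question for higher connectivity, in the following general problem.

> **Survivable Network (SN)**
> *Input:* An undirected graph $G=(V,E)$ with edge costs $c_e\ge0$, and requirements $r_{st}\in\{0,\dots,k\}$ for pairs of nodes.
> *Output:* A min-cost subgraph with $r_{st}$ internally node-disjoint $st$-paths for all $s,t$.

The **standard relaxation** minimizes $c\cdot x$ over $x\in[0,1]^E$. Its constraint for a pair $s,t$ is that $s$ can send $r_{st}$ units of flow to $t$, when each edge $e$ has capacity $x_e$ and each node other than $s,t$ has capacity $1$.

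For edge-disjoint paths, Jain [13] obtained ratio $2$ for all $k$. For SN, ratio $2$ is known when $k\le2$ [10]. For larger $k$ the best known ratio is $O(k^3\log n)$ [8]. To our knowledge, it was open whether a constant ratio is possible even for $k=3$. We remove the dependence on $n$ for all $k$.

**Theorem 1.** *SN has a deterministic algorithm, with running time polynomial in the input size, that returns a solution of cost $O(k^{18})$ times the optimum of the standard relaxation.*

Under standard complexity assumptions, SN has no ratio $k^{\varepsilon}$, for some fixed $\varepsilon>0$ and all large $k$ [5]. So polynomial dependence on $k$ is necessary. We have not tried to optimize the exponent, and the ratio of [8] remains better when $k^{15}$ exceeds $\log n$.

**Corollary 2.** *For every fixed $k$, SN admits a constant approximation ratio, and its standard relaxation has a constant integrality gap.*

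We derive Theorem 1 from an augmentation problem with unit costs.

> **Unit Augmentation (UA)**
> *Input:* A graph $G_0$ and an edge set $E$, both on $V$; an integer $\ell$; and a set of node pairs, called **demands**. Each demand is non-adjacent in $G_0\cup E$ and has at least $\ell$ internally disjoint paths in $G_0$.
> *Output:* A minimum size $F\subseteq E$ such that each demand has $\ell+1$ internally disjoint paths in $G_0\cup F$.

We regard both orderings of a pair as demands. For $A\subseteq V$, let $N(A)$ be the set of nodes outside $A$ that have a $G_0$-neighbor in $A$. Put $A^+=A\cup N(A)$ and $A^*=V\setminus A^+$.

The set $A$ **separates** a demand $(s,t)$ if $s\in A$ and $t\in A^*$, and in this case $|N(A)|\ge\ell$. It is **tight** if it separates some demand and $|N(A)|=\ell$. An edge **covers** $A$ if it joins $A$ to $A^*$. By Menger's theorem, $F$ is feasible iff it covers all tight sets. Let $\delta(A)$ be the set of edges in $E$ that cover $A$, and let
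$$\mathrm{LP}=\min\{x(E): x\ge0,\ x(\delta(A))\ge1\text{ for all tight }A\}.$$

**Theorem 3.** *Suppose that for all $\ell<k$ one can find in polynomial time a UA solution of size at most $\alpha\cdot\mathrm{LP}$. Then one can find in polynomial time an SN solution of cost at most $8k\alpha$ times the optimum of the standard relaxation.*

**Theorem 4.** *For $k\ge\max\{2,\ell+1\}$, a UA solution of size $O(k^{17})\cdot\mathrm{LP}$ can be found in deterministic polynomial time.*

| problem | previous | this paper |
|---|---|---|
| SN, $k\le2$ | $2$ [10] | – |
| SN, fixed $k\ge3$ | $O(\log n)$ [8] | $O(1)$ |
| SN, arbitrary $k$ | $O(k^3\log n)$ [8] | $O(k^{18})$ |
| Prize-Collecting SN | $O(k^3\log n)$ [12] | $O(k^{18})$ |

*Table 1: Previous ratios and ours.*

Our algorithm follows the scheme of growing moats and then deleting edges in reverse order [1, 11, 20]. For node-connectivity this scheme has a basic difficulty. A minimal uncovered tight set may cross a long chain of other tight sets, and pay at once for many edges that are later needed along the chain. We therefore credit a payment only to tight sets that do not cross the payer. An edge may then be paid for several times, but we show that this happens only $O(k^3)$ times.

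The remaining tight sets cannot be uncrossed, so the usual laminar family of witnesses is not available. We replace it by a bound on the overlap of witnesses (Lemma 17), similar in spirit to the anti-isolation lemma in [18]. We also use the random choice of terminals of Chuzhoy and Khanna [8]. They repeat this choice until all separators are handled, which costs the factor $\log n$. We use it only inside counting arguments, where one choice suffices.

We briefly survey related work. Ratios independent of $n$ were known for special requirements or costs:

- requirements incident to one root [17];
- uniform requirements on a set of terminals [15, 17];
- metric costs [7].

For uniform requirements on all nodes, constant ratios were obtained very recently for augmentation by one [3] and for $k$-connected spanning subgraphs [21]. Element-connectivity admits ratio $2$ [6, 10], and this is the subroutine of [8]. For unbounded $k$, SN is hard to approximate within $2^{\log^{1-\varepsilon}n}$ [14]. A different extension of the primal-dual method beyond uncrossable families appears in [2].

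Theorem 3 is proved in Section 2, and Theorem 4 in Sections 3–6. Together they give Theorem 1. Section 7 treats the prize-collecting version.

## 2. Reducing SN to UA (Theorem 3)

Let $m$ be the number of edges of $G$, let $x$ be an optimal solution of the standard relaxation, and let $L=c\cdot x$. If $L=0$, then by flow integrality the support of $x$ is a solution of cost zero. So assume $L>0$.

Delete the edges with $x_e<1/(2m)$. Each flow loses at most $1/2$, and each remaining edge costs at most $2mL$. Replace each remaining edge $e$ by a path of $\lceil mc_e/L\rceil+2$ edges, each of value $x_e$. The new graph has polynomial size, no two original nodes are adjacent in it, and the values of its edges sum to at most $4m$.

For $\ell=0,\dots,k-1$ we solve a UA instance on the new graph. Here $G_0$ consists of the edges selected so far, $E$ consists of the other edges, and the demands are the pairs with $r_{st}>\ell$. By induction, each demand has $\ell$ internally disjoint paths in $G_0$.

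Let $A$ be a tight set that separates $(s,t)$. The $st$-flow has value at least $\ell+1/2$, and at most $\ell$ units pass through $N(A)$. Hence $x(\delta(A))\ge1/2$. So the instance is feasible and $\mathrm{LP}\le8m$.

In total we select at most $8mk\alpha$ edges. Return the edges of $G$ whose entire paths were selected. They satisfy all requirements, and their cost is at most $(L/m)\cdot8mk\alpha=8k\alpha L$. This proves Theorem 3.

## 3. Properties of tight sets

From now on, fix a feasible UA instance and $k\ge\max\{2,\ell+1\}$. We use two simple facts without comment.

- If $A\subseteq B$, then $A^+\subseteq B^+$ and $B^*\subseteq A^*$.
- If $A$ separates a demand and $N(A)\subseteq Z$ with $|Z|=\ell$, then $A$ is tight and $N(A)=Z$. In particular, if $A$ is tight then so is $A^*$, with $N(A^*)=N(A)$ and $A^{**}=A$.

**Lemma 5.** *Let $B$ be tight, and suppose that $A\cap B$ separates a demand. Then $|N(A\cup B)|\le|N(A)|$. If in addition $A$ is tight and $|N(A\cup B)|\ge\ell$, then $A\cap B$ is tight and $(A\cap B)^*=A^*\cup B^*$.*

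**Proof.** Let $Y=(A^+\cap B^+)\setminus(A\cap B)$. Since $(A\cup B)^+=A^+\cup B^+$, we have
$$|N(A)|+|N(B)|=|N(A\cup B)|+|Y|.$$
Also $N(A\cap B)\subseteq Y$, so $|Y|\ge\ell$. This gives the first statement. Under the additional assumptions we get $|Y|=\ell$. Then $N(A\cap B)=Y$, which gives the second statement. ∎

The next lemma is a node version of a known property of three minimum edge-cuts, cf. [9].

**Lemma 6.** *For $i=1,2,3$, let $A_i$ be a tight set that separates $(s_i,t_i)$, and suppose that $s_i\in A_j^*$ whenever $i\ne j$. Then no node lies in two of the sets and in the boundary $N(\cdot)$ of the third. Also, no node lies in one of the sets and in the boundaries of both others.*

**Proof.** Let $Q_i=A_i\cap\bigcap_{j\ne i}A_j^*$. This set separates $(s_i,t_i)$, so $|N(Q_i)|\ge\ell$. For a node $y$, let $\mu(y)$ be the number of sets $N(Q_i)$ that contain $y$, and let $\nu(y)$ be the number of sets $N(A_i)$ that contain $y$.

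A node of $N(Q_i)$ lies in $A_i^+$, lies in no $A_j$ with $j\ne i$, and lies in some $N(A_h)$. Therefore:

- if $y$ lies in none of the sets $A_i$, then $\mu(y)\le\nu(y)$;
- if $y$ lies in exactly one, then $\mu(y)\le\min\{1,\nu(y)\}$;
- if $y$ lies in at least two, then $\mu(y)=0$.

Since $\sum_y\mu(y)\ge3\ell=\sum_y\nu(y)$, we have $\mu=\nu$ everywhere. The lemma follows. ∎

The following is the sampling argument of [8]; see also [19].

**Lemma 7.** *Let $(A_i,Z_i)$, $i=1,\dots,m$, be pairs of sets with $A_i\cap Z_i=\emptyset$, $|A_i|\le a$ and $|Z_i|\le2k$. Then there is a set of at least $m/(16k^a)$ indices such that $A_i\cap Z_j=\emptyset$ for all $i,j$ in it.*

**Proof.** Put each element into a set $T$ independently with probability $1/k$. Keep $i$ if $A_i\subseteq T$ and $Z_i\cap T=\emptyset$. Each index is kept with probability at least $k^{-a}(1-1/k)^{2k}\ge k^{-a}/16$. ∎

## 4. Growing moats (Theorem 4, first part)

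The first stage of the algorithm works in rounds. In round $\tau$ it chooses a family $P_\tau$ of tight sets, called **moats**. For a moat $B$, let $\hat B$ consist of $B$ and all nodes joined to $B$ by an edge of $E$. We need three definitions.

- A moat $B$ **serves** a tight set $S$ if $B\subseteq S$ and $\hat B\cap S^*\ne\emptyset$, or if $B\subseteq S^*$ and $\hat B\cap S\ne\emptyset$.
- A tight set is **open** in round $\tau$ if no moat of an earlier round serves it.
- A tight set $X$ is **eligible** in round $\tau$ if for every $v\in X^*$ there is a set $S\supseteq X$, open in round $\tau$, with $v\in S^*$.

If $S$ is open, then $S^*$ is open and $S$ is eligible. A set that is open or eligible in some round has the same property in all earlier rounds.

> **Stage 1.** For $\tau=1,2,\dots$, as long as some set is open:
> 1. Choose a maximal family $\mathcal O_\tau$ of pairwise disjoint inclusion-minimal open sets.
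> 2. Inside each member of $\mathcal O_\tau$ choose one inclusion-minimal eligible set. These sets form $P_\tau$.

The moats of one round are pairwise disjoint. For each moat $B$, fix a demand $(s_B,t_B)$ that it separates. The **kernel** of $B$ is the component of $G_0[B]$ that contains $s_B$. The kernel separates $(s_B,t_B)$, so its boundary is all of $N(B)$.

**Lemma 8.** *Let $B\in P_\tau$ and let $X$ be eligible in round $\tau$. If $B\cap X$ separates a demand and $|N(B\cup X)|\ge\ell$, then $B\subseteq X$.*

**Proof.** By Lemma 5, $B\cap X$ is tight and $(B\cap X)^*=B^*\cup X^*$. Thus $B\cap X$ is eligible, and it equals $B$ by minimality. ∎

We say that $B$ is **nested** with $S$ if $B\subseteq S$ or $B\subseteq S^*$.

**Lemma 9.** *Let $B$ be a moat. Let $S$ be open in the round of $B$ or in a later round, and let $S$ separate $(a,b)$.*

1. *If $s_B\in S$ and $b\in B^*$, then $B\subseteq S$.*
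2. *If $N(S)$ misses the kernel of $B$, then $B$ is nested with $S$.*
3. *If $s_B,t_B\notin N(S)$ and $a,b\notin N(B)$, then $B$ is nested with $S$.*

**Proof.** In part 1, $B\cap S$ separates $(s_B,t_B)$ and $B\cup S$ separates $(a,b)$. So Lemma 8 applies.

In parts 2 and 3 we have $s_B\notin N(S)$. Exchanging $S$ with $S^*$ and $a$ with $b$ if necessary, assume $s_B\in S$. In part 2 the kernel then lies in $S$, so $N(B)\cap S^*=\emptyset$. Thus $b\notin N(B)$ in both parts, and by part 1 we may assume $b\in B$.

Now $B\cap S^*$ separates $(b,a)$, and $B\not\subseteq S^*$. By Lemma 8, $|N(B\cup S^*)|<\ell$. In part 2 this is impossible, since $N(B)\subseteq N(B\cup S^*)$.

In part 3 it shows that $B\cup S^*$ does not separate $(s_B,t_B)$. Hence $t_B\notin S$, and so $t_B\in S^*$. Then both $B\cap S$ and $B\cup S$ separate $(s_B,t_B)$, and Lemma 8 gives $B\subseteq S$. ∎

An **antichain** is a family of moats, possibly from different rounds, none of which is contained in another. Put $q=32k^3$.

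**Lemma 10.** *A set of at most $k$ nodes meets the kernels of at most $q$ moats of an antichain.*

**Proof.** It suffices to show that a node $z$ lies in at most $32k^2$ of the kernels. Let $B_1,\dots,B_m$ be the moats of the antichain whose kernels contain $z$, ordered by rounds, and let $(s_i,t_i)$ be their demands.

By eligibility there is a set $S_i\supseteq B_i$, open in the round of $B_i$, with $t_i\in S_i^*$. Apply Lemma 7 to the pairs $(\{s_i,t_i\},\,N(B_i)\cup N(S_i))$. It keeps at least $m/(16k^2)$ indices. We show that it keeps at most two.

Let $i<j$ be kept indices. By Lemma 9(3), $B_i$ is nested with $S_j$. Both contain $z$, so $B_i\subseteq S_j$. Hence $t_j\in B_i^*$, and $B_i\cup B_j$ separates $(s_j,t_j)$.

Since $B_i\not\subseteq B_j$, Lemma 8 shows that $B_i\cap B_j$ separates no demand. So it contains neither $s_i$ nor $s_j$. By the choice of the kept indices, $s_i\in B_j^*$ and $s_j\in B_i^*$.

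Suppose that three indices are kept, say $1,2,3$. Walk from $z$ to $s_1$ inside the kernel of $B_1$, and consider the first node outside $B_2\cap B_3$. It lies in $B_1\cap B_2^+\cap B_3^+$ and in $N(B_2)\cup N(B_3)$. This contradicts Lemma 6. ∎

**Lemma 11.** *Every edge of $E$ covers at most $2(q+1)$ moats. Consequently, Stage 1 terminates, and $\sum_\tau|P_\tau|\le2(q+1)\cdot\mathrm{LP}$.*

**Proof.** Let $uv\in E$, and let $B_1,\dots,B_m$ be moats with $u\in B_j$ and $v\in B_j^*$, ordered by rounds. They all contain $u$, so their rounds are distinct. Choose $S_j\supseteq B_j$, open in the round of $B_j$, with $v\in S_j^*$.

For $i<j$ we have $B_i\not\subseteq S_j$, since otherwise $B_i$ would serve $S_j$. In particular $B_i\not\subseteq B_j$. Also, $B_j$ is not a proper subset of $B_i$, by the minimality of $B_i$. So these moats form an antichain.

No $B_i$ with $i<m$ is nested with $S_m$, because $u\in B_i\cap S_m$ and $B_i\not\subseteq S_m$. By Lemma 9(2), $N(S_m)$ meets all their kernels. Lemma 10 gives $m\le q+1$. The same bound holds with $u$ and $v$ exchanged.

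Finally, if $x$ is feasible for LP, then the number of moats is at most $\sum_Bx(\delta(B))\le2(q+1)\,x(E)$. ∎

We next describe the open sets of a fixed round $\tau$ in terms of connectivity. For $Z\subseteq V$, let $H(Z)$ be the hypergraph on $V\setminus Z$ with the following hyperedges:

- the edges of $G_0-Z$;
- the set $\hat B\setminus Z$, for every moat $B$ of an earlier round with $B\cap Z=\emptyset$.

**Lemma 12.** *A tight set $S$ is open iff it is a union of components of $H(N(S))$.*

**Proof.** If an earlier moat serves $S$, then it avoids $N(S)$, and its hyperedge meets both $S$ and $S^*$. Conversely, let $S$ be open. An earlier moat that avoids $N(S)$ is nested with $S$ by Lemma 9(2). It does not serve $S$, so its hyperedge lies in $S$ or in $S^*$. ∎

**Lemma 13.** *There is a set $M_\tau$ of at most $k|P_\tau|$ nodes that meets every set open in round $\tau$.*

**Proof.** For each $O\in\mathcal O_\tau$, put into $M_\tau$ one node of $O$ and all nodes of $N(O)$.

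Let $S$ be a minimal open set, and let it separate $(a,b)$. By Lemma 12, the component of $a$ in $H(N(S))$ is an open subset of $S$, so it equals $S$.

By the maximality of $\mathcal O_\tau$, the set $S$ meets some $O\in\mathcal O_\tau$. If $S$ meets $N(O)$, we are done. Otherwise, every moat whose hyperedge is used inside $S$ lies in $S$ and so avoids $N(O)$. Then $S$ is connected in $H(N(O))$ too. By Lemma 12, $S\subseteq O$, and hence $S=O$. ∎

## 5. Selecting the edges (Theorem 4, second part)

A **pair** of round $\tau$ is $g=(B_g,v_g)$, where $B_g\in P_\tau$ and $v_g\in\hat B_g\setminus B_g$. With each pair we associate an edge of $E$ that joins $B_g$ to $v_g$. The pair **serves** a tight set $S$ if $B_g\subseteq S$ and $v_g\in S^*$, or if $B_g\subseteq S^*$ and $v_g\in S$. In this case its edge covers $S$.

> **Stage 2.** Start with $F=\emptyset$, and go through the rounds from last to first. In round $\tau$:
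> 1. Let $\mathcal W$ be the family of sets that are open in round $\tau$ and not covered by $F$.
> 2. Choose an inclusion-minimal set $J_\tau$ of pairs of round $\tau$ such that every member of $\mathcal W$ is served by one of them.
> 3. Add the edges of these pairs to $F$.

By backward induction, after round $\tau$ is processed, $F$ covers all sets open in round $\tau$. Indeed, a member of $\mathcal W$ is not open in round $\tau+1$, so some pair of round $\tau$ serves it, and $J_\tau$ exists. All tight sets are open in round $1$, so the final $F$ is feasible.

By Lemma 11, the size bound of Theorem 4 follows from the next lemma.

**Lemma 14.** $|J_\tau|=O(k^{14})\cdot|P_\tau|$.

The rest of this section proves Lemma 14. Fix $\tau$ and write $J=J_\tau$. Let $F$ denote the edge set just before round $\tau$ is processed. The word "open" now refers to round $\tau$.

### 5.1. Witnesses

By the minimality of $J$, each $g\in J$ is the only pair of $J$ that serves some $S\in\mathcal W$. Replacing $S$ by $S^*$ if necessary, assume $v_g\in S$ and $B_g\subseteq S^*$. Let $Z_g=N(S)$, and let $(a_g,b_g)$ be a demand separated by $S$.

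Let $H_g$ be obtained from $H(Z_g)$ by adding the following hyperedges:

- the edges of $F$ that have no end in $Z_g$;
- for each $B\in P_\tau$ with $B\cap Z_g=\emptyset$, the set $\big(B\cup\{v:(B,v)\in J\setminus\{g\}\}\big)\setminus Z_g$.

Let $K_g$ be the component of $H_g$ that contains $a_g$.

**Lemma 15.** *The set $K_g$ belongs to $\mathcal W$, separates $(a_g,b_g)$, and has $N(K_g)=Z_g$. Moreover, $v_g\in K_g$ and $B_g\subseteq K_g^*$.*

**Proof.** The set $S$ is a union of components of $H_g$. For the hyperedges of $H(Z_g)$ this is Lemma 12. For the edges of $F$ it holds since $S\in\mathcal W$. For the moats of round $\tau$ it follows from Lemma 9(2), since only $g$ serves $S$.

Hence $K_g\subseteq S$ and $N(K_g)\subseteq Z_g$. So $K_g$ separates $(a_g,b_g)$ and is tight with boundary $Z_g$. It is open by Lemma 12, and $F$ does not cover it. Thus some pair of $J$ serves it.

A pair other than $g$ would give a hyperedge of $H_g$ that meets both $K_g$ and $K_g^*$. So this pair is $g$. Since $B_g\subseteq S^*\subseteq K_g^*$, we get $v_g\in K_g$. ∎

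A hyperedge of $H_g$ inside $K_g$ is either an edge of $G_0\cup F$, or the hyperedge of a moat $C\subseteq K_g$. The next lemma compares the hypergraphs of two pairs.

**Lemma 16.** *Let $f,g\in J$ satisfy $B_f\not\subseteq K_g$.*

1. *Let $\eta$ be the hyperedge in $H_g$ of a moat $C\subseteq K_g$. If $C\subseteq K_f$, then $\eta\cap K_f^*=\emptyset$. If $C\subseteq K_f^*$, then $\eta\cap K_f=\emptyset$.*
2. *If $K_g\cap Z_f=\emptyset$ and $K_g\cap K_f\ne\emptyset$, then $K_g\subseteq K_f$.*

**Proof.** A moat $C\subseteq K_g$ differs from $B_f$. So if $C\cap Z_f=\emptyset$, the hyperedge of $C$ in $H_f$ contains $\eta\setminus Z_f$. This gives part 1.

In part 2, all moats inside $K_g$ avoid $Z_f$. By the same observation, $K_g$ is connected in $H_f$. ∎

Apply Lemma 7, on the groundset $V\cup P_\tau$, to the pairs
$$\big(\{a_g,b_g,B_g\},\ \ Z_g\cup\{B\in P_\tau:B\cap Z_g\ne\emptyset\}\big),\qquad g\in J.$$
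The second set has at most $2\ell$ elements, since the moats of $P_\tau$ are disjoint. We obtain $J'\subseteq J$ with $|J'|\ge|J|/(16k^3)$ such that
$$a_f,b_f\notin Z_g\quad\text{and}\quad B_f\cap Z_g=\emptyset\qquad\text{for all }f,g\in J'.\tag{1}$$
By (1) and the definition of $H_g$, for distinct $f,g\in J'$ we have
$$v_f\in K_g\iff B_f\subseteq K_g\ \text{ and }\ v_f\notin Z_g.\tag{2}$$

Call a subset of $J'$ **free** if $B_f\not\subseteq K_g$ for all $f,g$ in it. By (2), in a free set $v_f\notin K_g$ whenever $f\neq g$.

### 5.2. Witnesses of a free set have small overlap

**Lemma 17.** *There is a bound $\lambda=O(k^{10})$ such that, for every free set, each node lies in $K_g$ for at most $\lambda$ of its members $g$.*

We need one more lemma for the proof.

**Lemma 18.** *Let $I\cup\{o\}$ be free, where $o\notin I$, and suppose that $a_j\in K_o$ for all $j\in I$. Then there are sets $I''\subseteq I'\subseteq I$ with $|I''|\ge|I|-2\ell$ and the following property. Each $j\in I''$ has a moat $C_j\subseteq K_j$, of round at most $\tau$, and a **partner** $\pi(j)\in(I'\cup\{o\})\setminus\{j\}$, such that:*

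- *(a) $C_j\not\subseteq K_i$ for all $i\in(I'\cup\{o\})\setminus\{j\}$;*
- *(b) $Z_{\pi(j)}$ meets the kernel of $C_j$, and $b_{\pi(j)}\in C_j^+$.*

**Proof.** For $L\subseteq I$, put $U(L)=K_o\cup\bigcup_{j\in L}K_j$ and $\varphi(L)=|N(U(L))|$. The set $U(L)\cap K_j$ separates $(a_j,b_j)$ for every $j\in I$. By Lemma 5, $\varphi$ does not increase when an index is added. Since $\varphi(\emptyset)=\ell$, all values of $\varphi$ lie in $[0,\ell]$.

Start from $I$, and repeatedly delete an index whose deletion increases $\varphi$. After at most $\ell$ deletions we reach a set $I'$ with $\varphi(I'\setminus\{j\})=\varphi(I')$ for all $j\in I'$. Write $U=U(I')$ and $W_j=U(I'\setminus\{j\})$. Let
$$I''=\{j\in I':K_j\cap N(W_j)=\emptyset\}.$$

If $j\in I'\setminus I''$, then $N(W_j)\not\subseteq N(U)$. These two sets have equal size, so there is a node $y_j\in N(U)\setminus N(W_j)$. This node lies in $Z_j$ and in no $Z_i$ with $i\in I'\setminus\{j\}$. So the nodes $y_j$ are distinct, and $|I'\setminus I''|\le|N(U)|\le\ell$. Thus $|I''|\ge|I|-2\ell$.

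Now fix $j\in I''$ and write $W=W_j$. Below, $i$ ranges over $(I'\cup\{o\})\setminus\{j\}$. Note that $W=\bigcup_iK_i$ and $W^*=\bigcap_iK_i^*$.

We have $K_j\subseteq W\cup W^*$ and $a_j\in W$, while $v_j\notin W$ by freeness. Since $K_j$ is connected in $H_j$, some hyperedge $\eta$ inside $K_j$ meets both $W$ and $W^*$. It is not an edge of $G_0\cup F$, since such an edge would cover some $K_i$. So $\eta$ is the hyperedge of a moat $C_j\subseteq K_j$. As $\eta$ meets every $K_i^*$, Lemma 16(1) gives (a).

The kernel of $C_j$ is connected in $G_0$ and avoids $N(W)$, so it lies in $W$ or in $W^*$. If it lies in $W^*$, then $C_j\subseteq K_i^*$ for all $i$, by Lemma 9(2). By Lemma 16(1), $\eta$ then misses $W$, a contradiction.

So the kernel lies in $W$, and $s_{C_j}\in K_i$ for some $i$. Let $\pi(j)$ be such an index. By (a), $C_j$ is not nested with $K_{\pi(j)}$. Parts 2 and 1 of Lemma 9 now give the two statements in (b). ∎

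By (a), the moats $C_j$ form an antichain. By Lemma 10, each set $Z_i$ meets at most $q$ of their kernels. In particular, each index is the partner of at most $q$ indices.

We will also use the following standard fact. A digraph on $m$ nodes in which all out-degrees, or all in-degrees, are at most $d$ has an independent set of size at least $m/(2d+1)$.

**Proof of Lemma 17.** We first show that in the setting of Lemma 18,
$$|I|=O(q^3).\tag{3}$$
We may assume $|I|\ge4k$, so that $|I''|\ge|I|/2$.

Call $j\in I''$ *light* if the kernel of $C_j$ meets $Z_i$ for at most $8q$ indices $i\in I'\cup\{o\}$. The total number of such incidences is at most $q(|I|+1)\le2q|I|$. So at least $|I|/4$ indices are light.

Let $j$ be light, and suppose that $b_{\pi(j)}\in K_i$ for some $i\in I'\setminus\{j\}$. Then $C_j^+$ meets $K_i$, so $C_j\not\subseteq K_i^*$. By (a), also $C_j\not\subseteq K_i$. By Lemma 9(2), $Z_i$ meets the kernel of $C_j$. Therefore $b_{\pi(j)}$ lies in at most $8q+1$ of the sets $K_i$, $i\in I'$.

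The light indices have at least $|I|/(4q)-1$ distinct partners in $I'$. On these partners, draw an arc $h\to i$ if $b_h\in K_i$. All out-degrees are at most $8q+1$. So there is an independent set $I_2$ with
$$|I_2|\ge\frac{|I|/(4q)-1}{16q+3}.$$

Apply Lemma 18 again, this time to $I_2\cup\{o\}$. If an index $j$ has a partner $h\in I_2$, then $b_h\in C_j^+\subseteq K_j^+$. By (1), $b_h\in K_j$, contradicting independence. So every partner is $o$, and hence $|I_2|-2\ell\le q$. This proves (3).

Now take a free set of size $m$ whose sets $K_g$ have a common node. Draw an arc $j\to i$ if $i\ne j$ and $a_j\in K_i$. By (3), all in-degrees are $O(q^3)$. Thus there is an independent set $L$ with $m=O(q^3)\,|L|$. By (1), $a_j\in K_i^*$ for all distinct $i,j\in L$.

Fix $i\in L$. For every other $j\in L$, the set $K_j$ meets $K_i$ and contains $v_j\notin K_i$. By Lemma 16(2), $K_j$ meets $Z_i$. By Lemma 6, a node of $Z_i$ lies in at most one of these sets $K_j$. Hence $|L|\le\ell+1$, and $m=O(kq^3)=O(k^{10})$. ∎

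### 5.3. Counting the pairs

Let $P'=\{B_g:g\in J'\}$. The pairs of $J'$ that have one given moat form a free set, by Lemma 15.

**Lemma 19.** *Every non-empty $Q\subseteq P'$ contains a moat $B$ with the following property. Among the pairs $g\in J'$ with $B_g=B$, at most $k\lambda$ have a member of $Q$ inside $K_g$.*

**Proof.** If no $K_f$ with $f\in J'$ contains a member of $Q$, then any $B$ will do. Otherwise choose such a set $K_f$ of minimum size, and let $B\in Q$ be contained in it.

Consider the pairs $g\in J'$ with $B_g=B$. By Lemma 17, for at most $k\lambda$ of them the set $K_g$ meets $Z_f\cup\{s_{B_f}\}$. Let $g$ be any of the others.

Then $B_f\not\subseteq K_g$ and $K_g\cap Z_f=\emptyset$. Also $g\ne f$, since $B\subseteq K_f$. By (2), $v_g\in K_f$. Lemma 16(2) gives $K_g\subseteq K_f$, and the inclusion is proper because $B\not\subseteq K_g$. By the choice of $f$, the set $K_g$ contains no member of $Q$. ∎

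**Proof of Lemma 14.** Apply Lemma 19 repeatedly, each time removing the moat found. This orders $P'$ as $B^1,B^2,\dots$. After discarding at most $k\lambda$ pairs per moat, every remaining pair $g$ with $B_g=B^j$ has $B^i\not\subseteq K_g$ for all $i\ge j$.

Charge each remaining pair $g$ to the moat $B^i\subseteq K_g$ with the largest index $i$. If $K_g$ contains no moat of $P'$, charge $g$ to a node of $M_\tau\cap K_g$, which exists by Lemma 13.

The pairs charged to one node of $M_\tau$ form a free set, since their sets $K_g$ contain no moat of $P'$. The pairs charged to one moat $B^i$ also form a free set: their own moats have indices larger than $i$, and their sets $K_g$ contain no moat with such an index. In both cases the sets $K_g$ have a common node. By Lemma 17, each node or moat is charged at most $\lambda$ times. Therefore
$$|J'|\le k\lambda|P_\tau|+\lambda\big(|P_\tau|+k|P_\tau|\big)\le3k\lambda|P_\tau|.$$
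Hence $|J|\le16k^3|J'|=O(k^{14})|P_\tau|$. ∎

## 6. A polynomial implementation (Theorem 4, last part)

By Lemma 11, applied with $k=\max\{2,\ell+1\}$, the number of moats is polynomial. It remains to implement a single round of each stage.

**The flow subroutine.** Suppose we are given a demand $(a,b)$, a set $X$, and a list of conditions of the form "$y\in S\Rightarrow w\in S^+$". Consider the tight sets $S\supseteq X$ that separate $(a,b)$ and satisfy the conditions. One maximum flow computation finds the unique smallest such set, or shows that none exists.

To see this, split each node $y$ into $y_{\rm in}$ and $y_{\rm out}$, with an arc $y_{\rm in}y_{\rm out}$ of capacity $1$ and a reverse arc of infinite capacity. Add an arc $y_{\rm out}w_{\rm in}$ of infinite capacity for each condition, and for each orientation $yw$ of an edge of $G_0$. The sources are the out-copies of $X\cup\{a\}$, and the sink is $b_{\rm in}$. Every cut has capacity at least $\ell$. The cuts of capacity exactly $\ell$ are those with source side
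$$\{y_{\rm out}:y\in S\}\cup\{y_{\rm in}:y\in S^+\},$$
where $S$ is one of the required sets.

**Open sets.** Let $S$ be a tight set that separates $(a,b)$. Then $S$ is open iff the following hold for every earlier moat $B$ and every $w\in\hat B$:

- if $b\in B^*$, then $s_B\in S\Rightarrow w\in S^+$;
- if $a\in B^*$, then $w\in S\Rightarrow s_B\in S^+$.

Necessity follows from Lemma 9(1), applied to $S$ and to $S^*$. For sufficiency, suppose that $B$ serves $S$. If $B\subseteq S$, then $b\in B^*$ and the first condition fails. If $B\subseteq S^*$, then the second fails.

So for each demand we can compute the smallest open set that separates it and contains a given set $X$. Taking $X=\emptyset$ yields all minimal open sets. Trying all demands also decides whether some open $S\supseteq X$ has a given node $v$ in $S^*$.

**Eligible sets.** For a demand $(s,t)$, start with the smallest tight set $X$ that separates it. Suppose that some $v\in X^*$ lies in $S^*$ for no open $S\supseteq X$. Then every eligible $X'\supseteq X$ has $v\in (X')^+$. Replace $X$ by the smallest tight set $X'\supseteq X$ that separates $(s,t)$ and has $v\in(X')^+$, and repeat.

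The set $X$ grows strictly, and it stays inside every eligible set that separates $(s,t)$. So we either find the smallest such eligible set or learn that there is none. The minimal eligible sets are the minimal ones among the sets found for the different demands.

**Stage 2.** By the same argument as for open sets, a pair $(B,w)$ of round $\tau$ does not serve an open set $S$ iff the two conditions above hold for this $B$ and $w$. An edge $yw\in F$ does not cover $S$ iff $y\in S\Rightarrow w\in S^+$ and $w\in S\Rightarrow y\in S^+$. Hence one flow computation per demand tests whether a given set of pairs serves all of $\mathcal W$. We obtain $J_\tau$ by deleting pairs one at a time.

This completes the proof of Theorem 4, and with it the proof of Theorem 1.

## 7. An additional application

Because Theorem 1 is relative to the standard relaxation, it combines with the threshold rounding of [4].

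> **Prize-Collecting SN**
> *Input:* An SN instance and penalties $p_{st}\ge0$.
> *Output:* A subgraph that minimizes its cost plus the penalties of the pairs whose requirements it does not meet.

**Corollary 20.** *Prize-Collecting SN admits ratio $O(k^{18})$.*

**Proof.** Minimize $c\cdot x+\sum p_{st}(1-y_{st})$ over $x,y$ with entries in $[0,1]$. For each pair, require an $st$-flow of value $r_{st}y_{st}$, where each edge $e$ has capacity $\min\{x_e,y_{st}\}$ and each node other than $s,t$ has capacity $y_{st}$. This is a linear relaxation of the problem.

Give up the pairs with $y_{st}<1/2$. Their penalties sum to at most twice the penalty term of the relaxation. For each remaining pair, divide its flow by $y_{st}$. This shows that the vector with entries $\min\{1,2x_e\}$ is feasible for the standard relaxation on the remaining pairs. Now apply Theorem 1. ∎
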